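\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\G}{\mathbb G}
\newcommand{\W}{\mathbb W}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\ee}{\mathbf e}
\newcommand{\av}{\mathbf a}
\newcommand{\ff}{\mathbf f}
\newcommand{\EE}{\mathbf E}
\newcommand{\sr}{\mathbf s}
\newcommand{\eps}{\varepsilon}
\newcommand{\sca}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\textit{#1}.}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Stable hypersurfaces in plentiful groups]{Sheeting and compactness for stable minimal hypersurfaces in plentiful groups}
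\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Schoen--Simon sheeting theorem for the horizontal area in every plentiful Carnot group, and in particular in the Heisenberg groups $\mathbb H^n$, $n\ge2$. A smooth embedded stable hypersurface with bounded area that lies in a thin vertical slab splits, in the interior, into intrinsic graphs with estimates of all orders, whatever its multiplicity. This fails in every other group of step $2$. We deduce that stable hypersurfaces with bounded area subconverge smoothly away from a closed set of dimension at most $Q-3$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Framework}

A basic question about minimal hypersurfaces in Carnot groups is whether closeness to a vertical hyperplane forces regularity. For perimeter minimizers, the first step in this direction is the approximation by intrinsic Lipschitz graphs. It was obtained in the Heisenberg groups $\mathbb H^n$ in \cite{M14,MS17}, the second paper relying on the height estimate of \cite{MV15}. Pinamonti, Stefani and Verzellesi \cite{PSV} extended it to \emph{plentiful groups}, the groups of step $2$ in which each horizontal hyperplane generates the second layer (see also \cite{LNPV}). This class contains all $H$-type groups except $\mathbb H^1$. At the other end of the theory, Lipschitz vanishing viscosity minimal graphs in $\mathbb H^n$, $n\ge2$, are smooth \cite{CCM}.

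Many variational problems lead to hypersurfaces that are only \emph{stable}. These can approach a hyperplane with any multiplicity, and one must rule out small necks between the sheets. In Riemannian geometry this is achieved by the sheeting theorem of Schoen and Simon \cite{SS}, on which compactness and min-max regularity in all dimensions rest; see \cite{W,B} for extensions.

Complete stable surfaces in $\mathbb H^1$ are classified \cite{DGNP,HRR}. In higher Heisenberg groups, Giovannardi, Pinamonti and Verzellesi \cite{GPV} obtained curvature estimates under three pointwise structural assumptions. Giovannardi and Verzellesi \cite{GV} showed that all three can fail, even for smooth entire minimizing intrinsic graphs. There are three obstacles to a general theory: no monotonicity formula is available \cite{DGN10}, the potential of the Jacobi operator has no sign, and the horizontal normal is singular at characteristic points.

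\subsection{Main results}

We refer to Section~\ref{s:prel} for the notation. Stable hypersurfaces are smooth and properly embedded, and they may have characteristic points. Their horizontal area is denoted by $\mu$.

\begin{theorem}[Sheeting]\label{t:main}
Let $\G$ be a plentiful group and $\Lambda>0$. There are positive constants $\delta_0$ and $C_J$, $J\ge0$, depending only on $\G$, $\Lambda$ and $J$, with the following property. If $\Sigma$ is stable in $B_1$ and
\[
\mu(B_1)\le\Lambda,\qquad \delta=\sup_\Sigma|x_1|\le\delta_0,
\]
then $\Sigma\cap\pi^{-1}(D_{1/2})$ has no characteristic points. It is the union of the intrinsic graphs of at most $C_0$ functions $\varphi_1<\dots<\varphi_q$ on $D_{1/2}$, and
\[
\|\varphi_i\|_{C^J(D_{1/2})}\le C_J\,\delta\qquad\text{for all } i \text{ and } J.
\]
\end{theorem}

The norms here are the Euclidean ones, so the theorem contains a pointwise curvature estimate. It characterizes plentiful groups among the groups of step $2$, see Remark~\ref{r:sharp}. We are not aware of an earlier estimate of this kind in any plentiful group.

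\begin{theorem}[Compactness]\label{t:comp}
Let $\G$ be a plentiful group of homogeneous dimension $Q$. Let $\Sigma_j$ be stable in an open set $\Omega\subset\G$, with locally uniformly bounded areas. There are a subsequence and relatively closed sets $Z\subset S\subset\Omega$ such that:
\begin{enumerate}
\item $\Sigma_j\to S$ locally in the Hausdorff distance;
\item $S\setminus Z$ is a smooth embedded minimal hypersurface without characteristic points, and in $\Omega\setminus Z$ the convergence is smooth, with locally finite multiplicity;
\item $Z$ has Hausdorff dimension at most $Q-3$ for the homogeneous distance.
\end{enumerate}
\end{theorem}

\begin{corollary}[Rigidity]\label{c:bern}
Let $\Sigma$ be stable in the whole of a plentiful group. Suppose that $\mu(B_{R_j})=O(R_j^{Q-1})$ and $\sup_{\Sigma\cap B_{R_j}}|\sca{x,v_j}|=o(R_j)$ for some radii $R_j\to\infty$ and unit vectors $v_j$. Then $\Sigma$ is a union of parallel vertical hyperplanes.
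\end{corollary}

These results concern smooth hypersurfaces and their limits; we make no claim about arbitrary stable sets of finite perimeter. We do not know whether $Q-3$ is optimal. In $\mathbb H^2$ it cannot be lowered below $Q-4$, the dimension of the characteristic set of the minimizing quadric $\{t=\sca{x,y}\}$ of \cite{GV}.

\subsection{Strategy and organization of the paper}

From \cite{SS} we take the tilt inequality, the harmonic approximation of the sheets, the induction on the multiplicity and the slicing argument of Section~\ref{s:comp}. The new difficulty is the vertical part $\alpha$ of the normal. Its square enters the tilt inequality with a constant that is not small, and it could concentrate on tiny necks.

We control $\alpha$ through a measure $\sigma_\lambda$, which records the flux of $\nabla\alpha$ across the level $|\alpha|\approx\lambda$. For small $\lambda$ it detects where $\alpha$ changes sign or direction, and stability shows that this happens in few balls. This step is inspired by the Poincar\'e inequality of Sternberg and Zumbrun \cite{SZ} and by the quantitative use of stability in \cite{CSV}. In the other balls we use that $\alpha$ is a vertical derivative of the height to show that its flux is quadratically small. Since $\alpha$ has the dimension of an inverse length, the exceptional balls are few enough to be cut out. The decay argument is therefore run twice: first away from these balls, to bound the flux, and then everywhere.

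Section~\ref{s:prel} sets up the calculus on stable hypersurfaces. Section~\ref{s:int} contains the integral estimates, and Section~\ref{s:flux} studies the flux. The excess decay is proved in Section~\ref{s:decay}. Sections~\ref{s:sheet} and~\ref{s:comp} prove the main results.

\section{Preliminaries}\label{s:prel}

\subsection{Plentiful groups}

We write $\G=\R^{m_1}\times\R^{m_2}$, with $Q=m_1+2m_2$ and
\[
(x,t)\star(x',t')=\big(x+x',\,t+t'+\tfrac12[x,x']\big).
\]
The bracket is bilinear and skew-symmetric, normalized by $|[x,x']|\le|x||x'|$. Balls $B_r(p)$ refer to the left-invariant distance given by $\max\{|x|,|t|^{1/2}\}$, and $B_r=B_r(0)$. The left-invariant fields are $X_i=\partial_{x_i}+\frac12[x,e_i]\cdot\partial_t$ and $T_k=\partial_{t_k}$, and $\nabla_\G=(X_1,\dots,X_{m_1})$. For $\alpha\in\R^{m_2}$ we define $J_\alpha=\sum_k\alpha_kJ_k$ by $\sca{J_\alpha x,x'}=\sca{\alpha,[x,x']}$.

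We assume that $\G$ is \emph{plentiful}: $[v^\perp,v^\perp]=\R^{m_2}$ for every unit vector $v$. A skew form of rank $2$ vanishes on a hyperplane, so $J_\alpha$ has rank at least $4$ when $\alpha\ne0$.

A \emph{vertical hyperplane} is a set $\{\sca{x,v}=h\}$. Let $\W=\{x_1=0\}$ and $D_r=\W\cap B_r$, and let $\omega$ be the Lebesgue measure of $D_1$. The projection $\pi\colon\G\to\W$ is given by $\pi(y\star se_1)=y$. The \emph{intrinsic graph} of $\varphi$ is $\{y\star\varphi(y)e_1\}$. Writing $X_i^\W$, $i\ge2$, for the horizontal fields of $\W$, we have
\begin{equation}\label{e:pi}
d\pi(X_1)=0,\qquad d\pi(X_i)=X_i^\W+x_1[e_1,e_i]\cdot\partial_t,\qquad d\pi(T_k)=\partial_{t_k}.
\end{equation}
The subgroup $\W$ is itself a Carnot group. Hence functions with $\nabla_\W f$ bounded in $L^1$ are precompact in $L^1_{\rm loc}$ up to additive constants \cite{GN}. Solutions of $\sum_i(X_i^\W)^2f=0$, which we call harmonic, satisfy interior estimates and the Harnack inequality \cite{BLU}.

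We often rotate $\R^{m_1}$ so that a given $v$ becomes $e_1$. The bracket then ranges in a compact family of plentiful brackets, over which all these facts are uniform. In compactness arguments we tacitly take a subsequence along which the brackets converge. Constants, including those implicit in $\lesssim$, may always depend on $\G$.

\subsection{Stable hypersurfaces}

Let $\Sigma$ be a smooth oriented hypersurface. Let $N=(N_H,N_V)$ and $\mathcal A$ be its unit normal and its area for the metric making the $X_i$ and $T_k$ orthonormal. The \emph{horizontal area} is $\mu=|N_H|\mathcal A$, and the \emph{characteristic set} is $\Sigma_0=\{N_H=0\}$. Off $\Sigma_0$ we put
\[
\nu=\frac{N_H}{|N_H|},\qquad \alpha=\frac{N_V}{|N_H|},\qquad E_i=X_i-\nu_i\partial_\nu,\qquad S_k=T_k-\alpha_k\partial_\nu,
\]
where $\partial_\nu=\sum_i\nu_iX_i$. The fields $E_i$ and $S_k$ are tangent to $\Sigma$. We write $\nabla=(E_1,\dots,E_{m_1})$, $\dv$ for the divergence with respect to $\mu$, and $\Delta=\dv\nabla$. We regard $A=\nabla\nu$ as a bilinear form on $\nu^\perp$. The \emph{tilt} is $g=|\nu'|$, where $\nu'=\nu-\nu_1e_1$; for a general direction it is $g_v=(1-\sca{\nu,v}^2)^{1/2}$. Integrals with no indicated measure are taken over $\Sigma$ with respect to $\mu$.

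\begin{definition}[Stability]
A smooth, oriented, properly embedded hypersurface $\Sigma$ of an open set $\Omega$ is \emph{stable in $\Omega$} if, for every $Y\in C_c^\infty(\Sigma;\R^{m_1+m_2})$, passing from $\Sigma$ to $(\mathrm{id}+sY)(\Sigma)$ decreases the horizontal area by at most $o(s^2)$.
\end{definition}

From now on $\Sigma$ is stable, so $\operatorname{tr}A=0$ off $\Sigma_0$ by the first variation formula. Identities like the following ones appear in \cite{DGN07,Mo1,GPV}; we derive them in our conventions.

\begin{lemma}[Identities]
Let $V=|A|^2+|J_\alpha\nu|^2-2\sum_k\sca{J_k\nu,\nabla\alpha_k}$. Off $\Sigma_0$ we have $|\alpha|\lesssim|A|$, the skew part of $A$ is $O(|\alpha|)$, and
\begin{gather}
\Delta x=(\dv E_i)_i=-J_\alpha\nu,\qquad \dv S_k=0,\qquad S_k\nu=\nabla\alpha_k-\alpha_kJ_\alpha\nu,\label{e:id1}\\
\dv(\nu_jX_i-\nu_iX_j)=\sca{\alpha,[e_i,e_j]},\label{e:id2}\\
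\Delta\nu=-V\nu+2\textstyle\sum_kJ_k\nabla\alpha_k-J_\alpha^2\nu.\label{e:id3}
\end{gather}
If $K$ is a right-invariant field and $k=\sca{K,N}/|N_H|$, then $\Delta k=-Vk$. In particular, $\Delta\alpha=-V\alpha$.
\end{lemma}

\begin{proof}
Near a non-characteristic point, solve $|\nabla_\G d|=1$ with $d=0$ on $\Sigma$. Extend $\nu=\nabla_\G d$, $\alpha_k=T_kd$ and $k=Kd$, and put $H=\sum_iX_i\nu_i$, which vanishes on $\Sigma$. For fields tangent to the level sets of $d$, $\dv$ is the Lebesgue divergence.

We have $X_i\nu_j-X_j\nu_i=\sca{\alpha,[e_i,e_j]}$. This identifies the skew part of $A$, and it gives $|\alpha|\lesssim|A|$ because $\G$ is plentiful. Differentiating $|\nabla_\G d|=1$ gives $\partial_\nu k=0$ and $\partial_\nu\nu=J_\alpha\nu$. Now \eqref{e:id1} and \eqref{e:id2} follow.

Commuting derivatives, $X_iH=\sum_jX_j^2\nu_i+2\sum_k\sca{J_ke_i,\nabla\alpha_k}$. Multiplying by $\nu_i$ and summing gives $\partial_\nu H=-V$. On $\Sigma$ we have $\Delta=\sum_jX_j^2-\partial_\nu^2$, and \eqref{e:id3} follows. Finally, $K$ commutes with the $X_j$, so $\Delta k=KH=k\,\partial_\nu H$.
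\end{proof}

\subsection{Characteristic points}

Let $F$ be a local defining function at a point of $\Sigma_0$. There the $X_i$ are tangent to $\Sigma$, and the skew part of $(X_iX_jF)$ has rank at least $4$. Hence $N_H$ has rank at least $2$ along $\Sigma$ (compare \cite{CKL}). So, locally, $\Sigma_0$ lies in a submanifold of $\Sigma$ of codimension $2$, and
\begin{equation}\label{e:char}
\mathcal A(\{|N_H|\le s\})=O(s^2).
\end{equation}
In particular, $|A|^2$, $|\nabla\alpha|$ and $V$ are locally $\mu$-integrable.

Cutting off with a function of $|N_H|/s$ and letting $s\to0$, we see that the divergence theorem holds across $\Sigma_0$ for tangent fields of length $O(|N_H|^{-1-\gamma})$, $\gamma<1$, with integrable divergence. This covers every integration by parts below, except one in Lemma~\ref{l:stab}. We call a function \emph{admissible} if it is locally bounded, locally Lipschitz off $\Sigma_0$, and has Riemannian gradient $O(|N_H|^{-1})$. Examples are $\nu$ and $g$.

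\subsection{The stability inequality}

For $\lambda>0$ we set
\[
w=w_\lambda=\sqrt{\lambda^2+|\alpha|^2},\qquad W=\nabla\log w,\qquad U_k=\nabla\alpha_k-\alpha_kW,\qquad \D=\frac{|\nabla\alpha|^2}{w^2}-|W|^2 .
\]
Then $w^2\D=|U|^2+\lambda^2|W|^2$, and
\begin{equation}\label{e:Lw}
\Delta w+V\frac{|\alpha|^2}{w}=w\D,\qquad Lw:=\Delta w+Vw=w\D+\frac{\lambda^2V}{w}.
\end{equation}
Also,
\begin{equation}\label{e:V}
V+|W|^2=|A|^2+|W-J_\alpha\nu|^2+O(|U|),\qquad |A|^2+|W-J_\alpha\nu|^2\gtrsim|A|^2+|W|^2 .
\end{equation}

\begin{lemma}[Stability inequality]\label{l:stab}
The quadratic form $\Q(wu)=\int w^2|\nabla u|^2-wLw\,u^2$ is non-negative on Lipschitz functions $u$ with compact support. For admissible $f$ with compact support, $\Q(f)=\int|\nabla f|^2-Vf^2$.
\end{lemma}

\begin{proof}
The area density of $(\mathrm{id}+sY)(\Sigma)$ is the norm of a vector depending smoothly on $s$ and equal to $N_H$ at $s=0$. By \eqref{e:char}, $|N_H|^{-1}\in L^1_{\rm loc}(\mathcal A)$. So, by dominated convergence, the area has a second order expansion. Its quadratic term comes from a local, symmetric, non-negative bilinear form $B$.

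Near any point, some right-invariant field $K$ is transversal to $\Sigma$. Its flow preserves the area. In flow coordinates $\Sigma$ is thus the graph of a function $z(y)$, with area $\int|\ell_y(Dz)|\,dy$ for affine maps $\ell_y$. Differentiating twice and using stationarity, we find, for fields supported in the chart,
\[
B(Y,Y')=\int k^2\,\nabla\zeta\cdot\nabla\zeta',\qquad k\zeta=\frac{\sca{Y,N}}{|N_H|},\quad k\zeta'=\frac{\sca{Y',N}}{|N_H|}.
\]
The translates of $\Sigma$ along another right-invariant field $K'$ are stationary. Differentiating their weak equation shows that $\dv(k^2\nabla(k'/k))=0$ weakly, also across $\Sigma_0$.

Take $\sca{Y,N}=|N_H|wu$ and $\sca{Y',N}=|N_H|wu'$ with $u,u'$ smooth. The function $b=w/k$ is smooth, and
\[
B(Y,Y')=\int w^2\,\nabla u\cdot\nabla u'+\int k^2\,\nabla b\cdot\nabla(buu').
\]
Off $\Sigma_0$ we have $\dv(k^2\nabla b)=kLw$. Near a point of $\Sigma_0$ we choose $K=T_j$. Then $b$ is a smooth function of the weak solutions $\alpha_i/\alpha_j$ and of $\alpha_j^{-2}$, and $k^2\nabla\alpha_j^{-2}=O(|N_H|^{-1})$. So we may integrate by parts, and the last integral equals $-\int wLw\,uu'$. A partition of unity and approximation give the first claim. The second follows by taking $u=f/w$ and integrating by parts.
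\end{proof}

\section{Integral estimates}\label{s:int}

\subsection{Curvature and excess}

We define the \emph{flux} $\sigma_\lambda=w_\lambda\D\,\mu$. Where $\alpha\ne0$ its density is
\[
w^{-1}|\alpha|^2\big|\nabla(\alpha/|\alpha|)\big|^2+\lambda^2w^{-3}\big|\nabla|\alpha|\big|^2,
\]
so $\sigma_\lambda$ and $\sigma_\kappa$ are comparable when $\lambda$ and $\kappa$ are. The scale-invariant \emph{excess} is $\EE=\ee+\av+\ff$, where
\[
\ee(r)=r^{1-Q}\int_{B_r}g^2,\qquad \av(r)=r^{3-Q}\int_{B_r}|\alpha|^2,\qquad \ff(r)=r^{4-Q}\sigma_{1/r}(B_r).
\]
We write $\ee(r,v)$ and $\EE(r,v)$ when $g$ is replaced by $g_v$. Below, $\phi$ always denotes a smooth cut-off function.

\begin{lemma}[Area controls curvature]\label{l:area}
If $\Sigma$ is stable in $B_1$ and $\frac12\le\rho<R\le1$, then
\[
\int_{B_\rho}|A|^2\lesssim\frac{\mu(B_R)}{(R-\rho)^2},\qquad \int_{B_\rho}w^2\D\le C_\rho\,\mu(B_1)\quad\text{for }\lambda=1.
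\]
\end{lemma}

\begin{proof}
By \eqref{e:V}, $wLw=w^2\D+\lambda^2V\ge c(w^2\D+\lambda^2|A|^2)-C\lambda^4$. So $\Q(w\phi)\ge0$ gives
\[
\int(\lambda^{-2}w^2\D+|A|^2)\phi^2\lesssim\int\lambda^2\phi^2+(1+\lambda^{-2}|\alpha|^2)|\nabla\phi|^2 .
\]
Choosing $\lambda$ to be a large multiple of $(R-\rho)^{-1}$, we get $\int_{B_\rho}|A|^2\le\frac12\int_{B_R}|A|^2+C(R-\rho)^{-2}\mu(B_R)$. The standard iteration over radii removes the first term on the right. Taking $\lambda=1$ then gives the second estimate.
\end{proof}

We shall use the pointwise inequality
\begin{equation}\label{e:log}
-\Delta\log w=\frac{|\alpha|^2}{w^2}V+|W|^2-\D\ge c\big(|A|^2+|W|^2\big)-C\D-C|A|^2\,\mathbf 1_{\{|\alpha|\le\lambda\}} .
\end{equation}
Where $|\alpha|\ge\lambda$, it follows from \eqref{e:V} and $|U|\le w\sqrt\D\lesssim|A|\sqrt\D$. Where $|\alpha|\le\lambda$, it follows from $|W|^2\le\D$ and $|\nabla\alpha|\lesssim\lambda\sqrt\D$. We fix $\gamma=\min\{c/4,1/2\}$, with $c$ as in \eqref{e:log}.

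\begin{lemma}[Linear estimates]\label{l:lin}
If $\Sigma$ is stable in $B_1$, $\rho<1$ and $\eps>0$, then
\begin{gather}
\int_{B_\rho}|A|^2\le C_\rho(\ee+\av)(1),\label{e:tilt}\\
\int_{B_\rho}|\alpha|^{2+\gamma}+\frac{|\nabla\alpha|^2}{w_1^2}\le C_\rho\,\EE(1),\label{e:high}\\
\int_{B_\rho}|\alpha|^2\le\eps\,\EE(1)+C_{\rho,\eps}\,\ee(1).\label{e:alpha}
\end{gather}
\end{lemma}

\begin{proof}
We prove the three estimates in turn.

\step{Proof of \eqref{e:tilt}}
Test \eqref{e:id3} with $\phi^2\nu'$ and combine the result with $\Q(g\phi)\ge0$. The terms containing $V$ cancel, and
\[
\int\phi^2\big(|\nabla\nu'|^2-|\nabla g|^2\big)\le\int g^2|\nabla\phi|^2+2\phi^2\sum_k\sca{\nabla\alpha_k,J_k\nu'}+C|\alpha|^2\phi^2 .
\]
After an integration by parts, the middle term is at most $C\int|\alpha|(|A|\phi^2+g\phi|\nabla\phi|)$. Almost everywhere, $|\nabla\nu'|^2-|\nabla g|^2=|A|^2-|A(\cdot,e)|^2$ for some unit vector $e\perp\nu$. The symmetric part of $A$ is trace-free and its skew part is $O(|\alpha|)$, so this is at least $c|A|^2-C|\alpha|^2$.

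\step{Proof of \eqref{e:high}}
Test \eqref{e:log}, for $\lambda=1$, with $(w^\gamma-1)\phi^2$. This produces the term $\gamma w^\gamma|W|^2\phi^2$. It is absorbed where $w$ is large, and elsewhere $|W|^2\lesssim\D$. As $w^\gamma-1\le|\alpha|^2$, we obtain
\[
\int\big((w^\gamma-1)|A|^2+w^\gamma|W|^2\big)\phi^2\lesssim\int(w\D+|A|^2)\phi^2+|\alpha|^2|\nabla\phi|^2 .
\]
Now use \eqref{e:tilt} and $|\nabla\alpha|^2=w^2(\D+|W|^2)$.

\step{Proof of \eqref{e:alpha}}
The vectors $[e_i,e_j]$ with $i,j\ge2$ span $\R^{m_2}$. So \eqref{e:id2} gives $|\int\alpha_kf|\lesssim\int g|\nabla f|$. We take $f=\phi^2\alpha_k/w_1$ and use $|\nabla(\alpha/w)|^2\le\D$ to get $\int\phi^2|\alpha|^2/w_1\le C_\rho\sqrt{\ee(1)\EE(1)}$. Use this where $|\alpha|\le M$, and \eqref{e:high} where $|\alpha|>M$, with $M$ large.
\end{proof}

In particular, Lemma~\ref{l:area} and \eqref{e:high} yield
\begin{equation}\label{e:crude}
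\EE(\rho)+\int_{B_\rho}|\nabla\alpha|+|V|\le C_\rho\,\mu(B_1)\qquad\text{for }\tfrac12\le\rho<1 .
\end{equation}

\subsection{Almost monotonicity}

Vertical derivatives are controlled in the following weak sense.

\begin{lemma}[Vertical derivatives]\label{l:S}
If $f$ and $u$ are admissible and $f$ has compact support, then
\[
\Big|\int f\,S_ku\Big|\lesssim\int|\nabla u|\big(|\nabla f|+|A||f|\big).
\]
\end{lemma}

\begin{proof}
Let $P$ be the orthogonal projection onto $\nu^\perp$. The commutator of $E_i$ and $E_j$ equals $\sum_k[Pe_i,Pe_j]_kS_k$, up to a horizontal tangent field of length $O(|A|)$. As $\G$ is plentiful, there are smooth functions $c_k^{ij}$ on the sphere such that $S_k=\sum c_k^{ij}(\nu)[E_i,E_j]$, up to a field of the same kind. Integrate by parts once.
\end{proof}

The next two results follow the scheme of Michael and Simon \cite{MiS}; see \cite{Mo2} for related inequalities in Carnot groups. Given an admissible $f$, put
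\[
\Theta(r)=r^{1-Q}\int_{B_r}f^2,\qquad \mathcal G(r)=r^{3-Q}\int_{B_r}|\nabla f|^2+|A|^2f^2 .
\]

\begin{lemma}[Almost monotonicity]\label{l:mono}
Assume that $B_R\Subset\Omega$ or that $f$ has compact support. Let $\beta>0$. If $\mathcal G(r)\le G_0(r/R)^\beta$ for $s\le r\le R$, then $\Theta(s)\le C\Theta(R)+C_\beta G_0$.
\end{lemma}

\begin{proof}
Let $F=f^2$, $\chi_r=\chi(|x|/r)$ and $\psi_r=\psi(t/r^2)$. Here $\chi,\psi\ge0$ are smooth, $\chi$ is non-increasing, and $\chi_1\psi_1$ is a cut-off between $B_{1/2}$ and $B_1$. Put $\tilde\Theta(r)=r^{1-Q}\int F\chi_r\psi_r$. Then
\[
r^Q\tilde\Theta'(r)=-\int F\psi_r\Big((m_1-1)\chi_r+\frac{|x|}r\chi'\Big)-2\sum_k\int F\chi_r\,T_k(t_k\psi_r).
\]
We apply the divergence theorem to $F\chi_r\psi_r\sum_ix_iE_i$, noting that $\sum_ix_iE_i\psi_r=-\frac12\sca{x,\nu}[x,\nu]\cdot\partial_t\psi_r$. This shows that $r^Q\tilde\Theta'(r)$ is the sum of
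\begin{itemize}
\item the non-negative term $-\int F\psi_r\chi'\sca{x,\nu}^2/(r|x|)$;
\item an error $O\big(r\int_{B_r}|\nabla F|+|A|F\big)$;
\item finitely many terms $\int F\,b(x/r,\nu)\,T_k\Psi$, where $b$ is smooth and $\Psi$ is $r^2\psi_r$ or $t_k\psi_r$.
\end{itemize}
In the last terms $|\Psi|\lesssim r^2$ and $|\nabla_\G\Psi|\lesssim r$. We write $T_k=S_k+\alpha_k\partial_\nu$ and move $S_k$ onto $Fb$. We have $S_kx=-\alpha_k\nu$, and we apply Lemma~\ref{l:S} with $u=F$ and $u=\nu$. The outcome is
\[
r^Q\tilde\Theta'(r)\ge-C\int_{B_r}r|\nabla F|+r|A|F+r^2|A||\nabla F|+r^2|A|^2F .
\]
Hence $r\tilde\Theta'\ge-C(\sqrt{\Theta\mathcal G}+\mathcal G)$. Since $\Theta(r/2)\lesssim\tilde\Theta(r)\lesssim\Theta(r)$, the number $M=\sup_{[s,R]}\Theta$ satisfies $M\le C\Theta(R)+C_\beta(\sqrt{MG_0}+G_0)$.
\end{proof}

\begin{proposition}[Sobolev inequality and density]\label{p:sob}
Let $d=Q-1$. For admissible $f\ge0$ with compact support,
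\begin{equation}\label{e:sob}
\sup_{s>0}s^2\mu(\{f>s\})^{\frac{d-2}d}\lesssim I(f):=\int|\nabla f|^2+|A|^2f^2 .
\end{equation}
If $p\in\Sigma$ and $B_r(p)\subset\Omega$, then $\mu(B_r(p))\gtrsim r^{d}$.
\end{proposition}

\begin{proof}
Let $R$ be a large multiple of $(\int f^2)^{1/d}$. Center $\Theta$ and $\mathcal G$ at a point $p\notin\Sigma_0$ with $f(p)>1$, so that $\Theta(0^+)>\omega$. By Lemma~\ref{l:mono}, for a small $c$ there is a largest $s\le R$ with $\mathcal G(s)\ge c(s/R)^2$. The same lemma gives $\Theta(5s)\lesssim1$. Therefore
\[
\mu(\{f>1\}\cap B_{5s}(p))\lesssim s^d\lesssim R^2\int_{B_s(p)}|\nabla f|^2+|A|^2f^2 .
\]
Vitali's lemma yields $\mu(\{f>1\})\lesssim(\int f^2)^{2/d}I(f)$. Applied to truncations of $f$, this gives $\mu(\{f>2s\})\lesssim\mu(\{f>s\})^{2/d}s^{-2}I(f)$. Multiplying by $s^{2d/(d-2)}$ and taking the supremum proves \eqref{e:sob}.

By \eqref{e:sob} and Lemma~\ref{l:area}, $\mu(B_\rho)^{(d-2)/d}\lesssim(R-\rho)^{-2}\mu(B_R)$. By De Giorgi's iteration, $\mu(B_{1/2})=0$ whenever $\mu(B_1)$ is small. The density bound follows by scaling.
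\end{proof}

\section{The vertical flux}\label{s:flux}

In this section $\Sigma$ is stable in $B_1$ with $\mu(B_1)\le\Lambda$, and constants may depend on $\Lambda$.

\subsection{Comparison of levels}

Let $\psi\ge0$ be a smooth function with compact support on $\Sigma$, and write $\sigma_\lambda(\psi)=\int\psi\,d\sigma_\lambda$. We subtract the first identity in \eqref{e:Lw} at two levels. Both $w_\lambda$ and $|\alpha|^2/w_\lambda$ are Lipschitz in $\lambda$, so
\begin{equation}\label{e:lev}
|\sigma_\lambda(\psi)-\sigma_\kappa(\psi)|\lesssim\max\{\lambda,\kappa\}\int|\Delta\psi|+|V|\psi .
\end{equation}
For $\kappa\le1$ we have $0\le|\alpha|^2(w_\kappa^{-1}-w_1^{-1})\le|\alpha|w_1^{-2}$. Also $|\int(w_1-1)\Delta\psi|\le C_\psi\int_{\spt\psi}|\alpha|^2$, because $|\Delta\psi|\le C_\psi(1+|\alpha|)$. Hence
\begin{equation}\label{e:one}
\sigma_1(\psi)\le\sigma_\kappa(\psi)+\int\nabla w_\kappa\cdot\nabla\psi+C_\psi\int_{\spt\psi}|A|^2+\frac{|\alpha||\nabla\alpha|}{w_1^2}.
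\end{equation}

Next let $\phi=1$ on the supports of finitely many cut-offs $\zeta_i$ with disjoint supports. Then $\Q(w\phi,\zeta_i)=-\int\zeta_iLw$. Applying the Cauchy--Schwarz inequality for $\Q$ to $w\phi$ and linear combinations of the $\zeta_i$, we get from \eqref{e:Lw} and \eqref{e:crude}
\begin{equation}\label{e:count}
\sum_i\frac{\big(\sigma_\lambda(\zeta_i)-\lambda\int|V|\zeta_i\big)_+^2}{\int|\nabla\zeta_i|^2+|V|\zeta_i^2}\le\Q(w\phi)\le C_\phi\Big(\lambda^2+\int_{\spt\phi}|\alpha|^2\Big).
\end{equation}

\begin{lemma}[Thin slabs]\label{l:small}
Consider a sequence of hypersurfaces as above, and let $\frac12\le\rho<1$. If $\int_{B_1}|A|^2\to0$, then $\sigma_1(B_\rho)\to0$. If $\sup_\Sigma|x_1|\to0$, then $\EE(\rho)\to0$.
\end{lemma}

\begin{proof}
For the first claim use \eqref{e:one} with $\kappa\to0$. Its terms tend to $0$ by \eqref{e:count}, by $|\int w_\kappa\Delta\psi|\le C_\psi\int(\kappa+|\alpha|)(1+|\alpha|)$, and by \eqref{e:high} and \eqref{e:crude}.

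For the second claim, note that $|\nabla x_1|=g$ and $|\Delta x_1|\le|\alpha|g$. Hence $\int g^2\phi^2\lesssim\int x_1^2(|\alpha|^2\phi^2+|\nabla\phi|^2)\to0$. By \eqref{e:alpha} and \eqref{e:crude}, $\alpha\to0$ in $L^2$ on smaller balls. By \eqref{e:tilt} the same holds for $A$, and the first claim applies.
\end{proof}

\subsection{Balls with little flux at a low level}

The next estimate is the core of the paper.

\begin{proposition}[Conditional flux estimate]\label{p:flux}
There are an integer $\ell$ and a constant $M$, depending on $\G$ and $\Lambda$, with the following property. If $|x_1|\le1/20$ on $\Sigma$, $\tau\in(0,1)$, $\lambda\le\tau^\ell$ and $\sigma_\lambda(B_1)\le\tau^\ell$, then
\begin{equation}\label{e:H}
\ff(1/4)\le M\Big((\ee+\av)(1)+\sqrt{\av(1)\EE(1)}+\tau\Big).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{e:crude} we may assume that $\tau$ is small. By \eqref{e:lev}, $\sigma_\kappa(B_{3/4})\lesssim\kappa$ for all $\kappa\in[\tau^\ell,1]$. We now reset $\lambda=\tau^\ell$, and $w,W,\D$ refer to this level.

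\step{Step 1: a level that is almost never attained}
For $\kappa\ge\lambda$ put $\eta=\min\{w/\kappa,\kappa/w\}$. We test \eqref{e:log} with $\eta^s\phi^2$, where $0<s\le\gamma$ and $\spt\phi\subset B_{3/4}$. We have $\eta^s\D\le(\lambda/\kappa)^sw\D/\lambda$, and $\eta^s\lesssim(\lambda/\kappa)^s$ on $\{|\alpha|\le\lambda\}$. Therefore
\begin{equation}\label{e:cacc}
\int\eta^s\big(|A|^2+|W|^2\big)\phi^2\lesssim\int\eta^s|\nabla\phi|^2+(\lambda/\kappa)^s .
\end{equation}
We use Moser's iteration, starting from the small exponent $s_0=|\log\tau|^{-1}$. Let $\chi=d/(d-1)$ and $s_i=\chi^is_0$, let $\rho_i=\frac58+\frac182^{-i}$, and set
\[
Z_i=\int_{B_{\rho_i}}\eta^{s_i}+(\lambda/\kappa)^{s_i}.
\]
By \eqref{e:cacc} and \eqref{e:sob}, $Z_{i+1}\le(C4^iZ_i)^\chi$ as long as $s_i\le\gamma$. Hence $Z_i\le(C'Z_0)^{\chi^i}$, with $C'$ independent of $\ell$.

For $\kappa=\tau^j$ we have $\eta^{s_0}=\exp(-|j-\log w/\log\tau|)$, and the sum of these functions over $j$ is bounded. So some $j$ with $1\le j\le\ell/2$ gives $Z_0\le C/\ell+e^{-\ell/2}$. We fix $\ell$ so large that $C'Z_0\le e^{-\chi/\gamma}$ for this $\kappa$. At the last index $i$ with $s_i\le\gamma$ we get $Z_i\le\tau$. Then \eqref{e:cacc} gives $\int_{B_{1/2}}\eta^2|W|^2\lesssim\tau$.

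Let $u=\alpha/w_\kappa=(\alpha/w)(w/w_\kappa)$. Since $|\nabla u|^2\lesssim\eta^2|W|^2+w\D/\kappa$, we conclude that
\begin{equation}\label{e:u}
\int_{B_{1/2}}|\nabla u|^2\lesssim\tau,\qquad \sigma_\kappa(B_{3/4})\lesssim\tau .
\end{equation}

\step{Step 2: the linear term cancels}
Let $\psi=\psi_0\circ\pi$, where $\psi_0$ is a cut-off between $D_{1/3}$ and $D_{2/5}$. On $\Sigma$ it is supported in $B_{1/2}$ and equals $1$ in $B_{1/4}$. By \eqref{e:one}, \eqref{e:u} and Lemma~\ref{l:lin}, it suffices to bound
\[
\int\nabla w_\kappa\cdot\nabla\psi=\sum_k\int u_k\,\nabla\alpha_k\cdot\nabla\psi
\]
by $C\int_{B_{1/2}}(g^2+|A|^2+|\nabla u|^2)$.

Let $f=\partial_\nu\psi$. Since $X_1\psi=0$, we have $|f|\lesssim g$ and $|\nabla f|\lesssim|A|+g$. By \eqref{e:id1},
\[
\nabla\alpha_k\cdot\nabla\psi=S_kf-\partial_\nu T_k\psi+O(|\alpha|g+|\alpha|^2).
\]
By Lemma~\ref{l:S},
\[
\Big|\int u_kS_kf\Big|=\Big|\int fS_ku_k\Big|\lesssim\int_{B_{1/2}}|\nabla u|(|A|+g).
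\]
Since $X_1T_k\psi=0$, we also have $\partial_\nu T_k\psi=-\nu_1\nabla x_1\cdot\nabla T_k\psi+O(g^3)$. Finally,
\[
\Big|\int u_k\nu_1\nabla x_1\cdot\nabla T_k\psi\Big|=\Big|\int T_k\psi\,\dv(u_k\nu_1\nabla x_1)\Big|\lesssim\int_{B_{1/2}}g\,(|\nabla u|+|A|).\qedhere
\]
\end{proof}

\section{Excess decay}\label{s:decay}

\subsection{Blow-up}

Let $q\ge1$ be an integer. We say that $\Sigma$ is \emph{$(q,\delta)$-flat in $B_r(p)$} in the direction $v$ if it is stable there, $p\in\Sigma$, and
\[
\mu(B_r(p))\le(q+\tfrac12)\,\omega r^{Q-1},\qquad |\sca{x-x(p),v}|\le\delta r\ \text{ on }\Sigma\cap B_r(p).
\]
The default direction is $e_1$. We fix $\delta_*\le1/20$ such that $(q+1)(1-\delta_*)^{Q-1}>q+\frac34$, and put $D=D_{1-\delta_*}$. From now on constants may depend on $q$. The \emph{slope} of $\Sigma$ is $\xi=-\nu'/\nu_1$.

\begin{lemma}[Harmonic blow-up]\label{l:blow}
Let $\Sigma_j$ be stable in $B_1$, with $\mu_j(B_1)\le(q+\frac34)\omega$, $|x_1|\le\delta_*$ and $\EE_j(1)\le\eps_j\to0$. Along a subsequence there are $q'\le q$ and heights $h_1\ge\dots\ge h_{q'}$ with the following properties.
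\begin{enumerate}
\item In $\pi^{-1}(D)$, $\mu_j$ converges to the sum of the area measures of the hyperplanes $\{x_1=h_i\}$, and $\Sigma_j$ converges locally to their union in the Hausdorff distance.
\item Over each point of a set $\mathcal R_j\subset D$, $\Sigma_j$ has exactly $q'$ points. They have heights $u_1>\dots>u_{q'}$ and slopes $\xi_i$, and $g\le1/4$ at each of them. Locally, $D\setminus\mathcal R_j$ and its preimage in $\Sigma_j$ have measure $O(\eps_j)$, and the integral of $g^2$ over the preimage is $o(\eps_j)$.
\item If all $h_i=0$, there are numbers $h_{ij}$ and harmonic functions $f_i$ on $D$, with $\|f_i\|_{C^2(D_{1/2})}\le C$, such that
\[
\mathbf 1_{\mathcal R_j}\frac{u_i-h_{ij}}{\sqrt{\eps_j}}\to f_i\ \text{ in }L^1_{\rm loc},\qquad \mathbf 1_{\mathcal R_j}\frac{\xi_i}{\sqrt{\eps_j}}\to\nabla_\W f_i\ \text{ in }L^2_{\rm loc}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
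We drop $j$ and work over a disk compactly contained in $D$. Let $\delta$ be the supremum of $|x_1|$ over it. By Lemma~\ref{l:lin} and Chebyshev's inequality,
\begin{equation}\label{e:bounds}
\int|A|^2\lesssim\eps,\qquad\int|\nabla\alpha|\lesssim\sqrt\eps,\qquad\int_{\{g\ge1/4\}}1+|A|+|\nabla\alpha|\lesssim\eps .
\end{equation}
By \eqref{e:sob} applied to $g\phi$, the functions $g^2/\eps$ are equi-integrable.

\step{Step 1: counting the sheets}
For $F$ supported in $\{g\le1/2\}$, let $\pi_\#F(y)$ be the sum of $F$ over $\Sigma\cap\pi^{-1}(y)$. Then $\int\pi_\#F\,dy=\int F|\nu_1|$. Off $\pi(\Sigma_0)$ this is a locally finite sum over smooth graphs. The set $\pi(\Sigma_0)$ is closed and has codimension $2$, so it is removable for $W^{1,1}$.

By \eqref{e:pi}, $\partial_{t_k}$ and $X_i^\W$ lift to the tangent fields
\[
\hat T_k=T_k-\frac{\alpha_k}{\nu_1}X_1,\qquad \hat X_i=X_i-\frac{\nu_i}{\nu_1}X_1-x_1[e_1,e_i]\cdot\hat T .
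\]
Note that $\hat T_k-S_k$ is a horizontal tangent field of length $O(|\alpha|)$. We write $\hat\nabla$ for the collection of all these lifts.

Let $\varrho\in[0,1]$ be a smooth function of $g$, equal to $1$ for $g\le1/4$ and to $0$ for $g\ge1/2$. By \eqref{e:id1} and \eqref{e:bounds}, $\int|\hat\nabla\varrho|\lesssim\eps$. So the Euclidean gradient of $n=\pi_\#\varrho$ is $O(\eps)$ in $L^1$. Moreover, $n$ is an integer outside a set of measure $O(\eps)$. By the Poincar\'e inequality, $\|n-q'\|_{L^1}\lesssim\eps$ for an integer $q'$, which we may assume independent of $j$ and of the disk. The choice of $\delta_*$ gives $q'\le q$.

Let $\mathcal R_j$ be the set of points where $n=q'$ and whose fibre avoids $\Sigma_0\cup\{g>1/4\}$. Then (2) holds.

\step{Step 2: separating the sheets}
Let $m(p)$ be the sum of $\varrho$ over the points of the fibre of $p$ that lie above $p$. Since $\Sigma$ is embedded, the local graphs do not cross, and $m$ is smooth near $\spt\varrho$ away from $\pi^{-1}(\pi(\Sigma_0))$. Let $\Gamma$ be smooth and non-decreasing, equal to $0$ below $1/4$ and to $1$ above $3/4$. For $1\le i\le q'$ put
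\[
\varrho_i=\Gamma(m+\varrho-i+1)-\Gamma(m-i+1).
\]
Over $\mathcal R_j$ this is the indicator of the $i$-th point, and $\pi_\#\varrho_i\le1$ everywhere. Moreover,
\[
|\hat\nabla\varrho_i|\lesssim|\hat\nabla\varrho|+\varrho\,\mathbf 1_{\{m\le i\}}\,\pi_\#|\hat\nabla\varrho| .
\]
The sum of $\varrho\mathbf 1_{\{m\le i\}}$ over a fibre is at most $i+1$, so $\int|\hat\nabla\varrho_i|\lesssim\eps$. We extend $u_i$ and $\xi_i$ to the disk as $\pi_\#(\varrho_ix_1)$ and $\pi_\#(\varrho_i\xi)$.

\step{Step 3: the limit}
On $\spt\varrho$, using \eqref{e:id1} and $\operatorname{tr}A=0$, we find
\begin{gather*}
\hat Xx_1=\xi+O(\delta|\alpha|),\qquad |\hat X\xi|\lesssim|A|+\delta(|\nabla\alpha|+|A|^2),\\
\Big|\sum_{l\ge2}\hat X_l\sca{\xi,e_l}\Big|\lesssim g|A|+\delta(|\nabla\alpha|+|A|^2).
\end{gather*}
Hence
\[
\|\nabla_\W u_i-\xi_i\|_{L^1}+\|\dv_\W\xi_i\|_{L^1}\lesssim\delta\sqrt\eps+\eps,\qquad \|\xi_i\|_{L^2}+\|\nabla_\W\xi_i\|_{L^1}\lesssim\sqrt\eps .
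\]
So $u_i$ tends to a constant $h_i$ in $L^1_{\rm loc}$. This gives the convergence of the measures, and the Hausdorff convergence follows from the density bound of Proposition~\ref{p:sob}.

If all $h_i=0$, then $\delta\to0$. Let $h_{ij}$ be the mean of $u_i$ on $D_{1/2}$. By compactness, $(u_i-h_{ij})/\sqrt\eps$ and $\xi_i/\sqrt\eps$ converge in $L^1_{\rm loc}$. The limits are a harmonic function $f_i$ and its horizontal gradient. Equi-integrability upgrades the second convergence to $L^2_{\rm loc}$.
\end{proof}

Apply Lemma~\ref{l:small}, and then Lemma~\ref{l:blow}(1) in a ball of radius close to $1$. Arguing by contradiction, we obtain the following.

\begin{lemma}[Change of center]\label{l:center}
For every $\eps>0$ there is $\delta>0$ such that the following holds. If $\Sigma$ is $(q,\delta)$-flat in $B_1$ and $p\in\Sigma\cap B_{3/4}$, then $\Sigma$ is $(q,\delta_*)$-flat in $B_{1/8}(p)$, and its excess in that ball is at most $\eps$.
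\end{lemma}

\subsection{Iteration}

We shall prove the following statement by induction on $q$.

\smallskip
\noindent$(\mathrm S_q)$ \emph{For every $k>0$ there is $\delta>0$ such that, if $\Sigma$ is $(q,\delta)$-flat in $B_1$, then $0\notin\Sigma_0$ and $g(0)\le k$.}
\smallskip

In the rest of this section we assume $(\mathrm S_{q-1})$ if $q\ge2$, and we fix constants $M$ and $\delta_1>0$. We say that $\mathrm H(r,\tau)$ \emph{holds} if the inequality \eqref{e:H}, rescaled to $B_r$, holds in every direction in which $\Sigma$ is $(q,\delta_1)$-flat in $B_r$.

When two sheets are far apart compared with the excess, they may have different slopes, and the excess need not decay. To handle this case we follow the \emph{spread}
\[
\sr(r)=r^{-Q}\inf_{h\in\R}\int_{B_{r/4}}|x_1-h| .
\]

\begin{lemma}[One step]\label{l:step}
There are $C_*,C_\sharp\ge1$, depending on $q$ and $M$, with the following property. For every sufficiently small $\theta\in16^{-\mathbb N}$ and every $k>0$ there is $\eps_*>0$ such that, if $\Sigma$ is $(q,\delta_*)$-flat in $B_1$, $\EE(1)\le\eps\le\eps_*$, and $\mathrm H(r,\theta\eps)$ holds for $\theta\le r\le1$, then one of the following occurs.
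\begin{enumerate}
\item[(i)] $0\notin\Sigma_0$ and $g(0)\le k$.
\item[(ii)] $\sr(1)<C_\sharp\sqrt\eps$. Moreover, $\Sigma$ is $(q,\delta_*)$-flat in $B_\theta$ in a direction $v$ with $|v-e_1|\le C\sqrt\eps$, and $\EE(\theta,v)\le\eps/2$.
\item[(iii)] $\Sigma$ is $(q,\delta_*)$-flat in $B_\theta$, $\EE(\theta)\le C_*\eps$, and $\sr(\theta)\ge\max\{C_*\sr(1),\,C_\sharp\sqrt{C_*\eps}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\theta$, and suppose that all alternatives fail along a sequence with $\eps=\eps_j\to0$. We apply Lemma~\ref{l:blow}. Since $0\in\Sigma_j$, some $h_i$ is zero. If another one is not, then $\Sigma_j$ is $(q-1,o(1))$-flat in a small fixed ball, and (i) follows from $(\mathrm S_{q-1})$. So all $h_i=0$. Then $\Sigma_j$ is $(q,o(1))$-flat in each fixed ball $B_r$, $r\le1/4$, in every direction $v=e_1+o(1)$.

For such $v$ we combine \eqref{e:alpha} at scale $r$ with $\mathrm H(r/4,\theta\eps)$. Young's inequality gives
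\begin{equation}\label{e:rec}
(\av+\ff)(r/16)\le2^{-9}(\av+\ff)(r)+C_M\big(\ee(r,v)+\theta\eps\big)\qquad\text{for }16\theta\le r\le1/16 .
\end{equation}
Put
\[
G_j=\frac{h_{1j}-h_{q'j}}{\sqrt{\eps_j}}+f_1(0)-f_{q'}(0).
\]
We may assume that $G_j\to G\in[0,\infty]$. By Lemma~\ref{l:blow}, $\sr(1)\le C_1(G_j+1)\sqrt\eps$ for large $j$, and we take $C_\sharp=3C_1$. If $G<\infty$, the differences $(u_i-u_{i+1})/\sqrt\eps$ converge to non-negative harmonic functions, whose values at $0$ add up to $G$.

\step{Case 1: $G\le\sqrt\theta$}
By the Harnack inequality and interior estimates, $|\nabla_\W f_i(0)-\nabla_\W f_1(0)|\lesssim\sqrt\theta$. Let $v$ be the unit vector parallel to $e_1-\sqrt\eps\,\nabla_\W f_1(0)$. Parts (2) and (3) of Lemma~\ref{l:blow} give $\ee(r,v)\lesssim(r^2+\theta)\eps$ for $\theta\le r\le1/16$ and large $j$. Iterating \eqref{e:rec} yields $\EE(\theta,v)\le C_M\theta\eps$. So (ii) holds if $\theta$ is small.

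\step{Case 2: $G>\sqrt\theta$}
Now $\ee(r)\lesssim\eps$ in the same range. By \eqref{e:rec}, $\EE(\theta)\le C_*\eps$ with $C_*$ independent of $\theta$. We integrate $u_1-u_{q'}$ over $\mathcal R_j\cap D_{\theta/8}$, using the Harnack inequality if $G<\infty$. This gives $\sr(\theta)\ge c\,\theta^{-1}G_j\sqrt\eps$ for large $j$. So (iii) holds if $\theta$ is small.
\end{proof}

\begin{lemma}[Iteration]\label{l:iter}
Given $\beta,k>0$, there are $\eps_0,\tau_0,C>0$ with the following property. Let $\Sigma$ be $(q,\delta_*)$-flat in $B_1$ with $\EE(1)\le\eps_0$. Let $s\in[0,1)$, and suppose that $\mathrm H(r,\tau_0r^\beta)$ holds for $s<r\le1$. Then either $0\notin\Sigma_0$ and $g(0)\le k$, or else $s>0$ and $\mu(B_r)\le Cr^{Q-1}$ for $s\le r\le1$.
\end{lemma}

\begin{proof}
Choose $\theta$ as in Lemma~\ref{l:step} with $\theta^\beta\le1/2$, and put $\tau_0=\theta\eps_0$. We apply that lemma, with $k/2$ in place of $k$, at the scales $\theta^n$ for which $\theta^{n+1}>s$, until (i) occurs. The bounds $\eps_n$ and directions $v_n$ are updated according to (ii) or (iii). Since $\eps_n\ge2^{-n}\eps_0$, the hypothesis on $\mathrm H$ is met at each step.

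If (iii) occurs, then (ii) is excluded at the next step, and hence at all later steps. From then on the direction is fixed, the spread grows geometrically, and the ratio of $\eps_n$ to the spread does not increase. The spread of a flat hypersurface is bounded. So there are finitely many such steps, and $\eps_n\le C\sqrt{\eps_0}$ throughout. Also $|v_n-e_1|\le C\sqrt{\eps_0}$. For small $\eps_0$ the iteration is therefore legitimate, and (i) gives the first conclusion.

Suppose that (i) never occurs. If $s>0$, flatness at the scales $\theta^n$ gives the area bound. If $s=0$, then (ii) occurs at every step, so $\EE(\theta^n,v_n)\to0$ and $v_n\to v$. If $0$ were characteristic, then $|\alpha|\ge c_\Sigma/r$ in $B_r$, and $\av(r)$ would not tend to $0$ by the density bound. Hence $0\notin\Sigma_0$ and $\nu(0)=\pm v$.
\end{proof}

\section{The sheeting theorem}\label{s:sheet}

\subsection{Removing the condition on the flux}

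\begin{proposition}[Linear flux estimate]\label{p:X}
Assume $(\mathrm S_{q-1})$ if $q\ge2$. There are $\delta_1,M>0$ such that $\ff(1/4)\le M(\ee+\av)(1)$ whenever $\Sigma$ is $(q,\delta_1)$-flat in $B_1$.
\end{proposition}

\begin{proof}
Let $E=\int_{B_{3/4}}g^2+|\alpha|^2$. By Lemma~\ref{l:small}, $E$ is as small as we wish if $\delta_1$ is small. If $E=0$ there is nothing to prove; otherwise we put $\lambda=\sqrt E$. A small constant $k_0=k_0(\G)$ will be fixed in Step~2.

\step{Step 1: the tilted set is covered by few balls}
Let $\ell$ be given by Proposition~\ref{p:flux} for $\Lambda=(q+\frac12)\omega$. We apply Lemma~\ref{l:iter} with the constant $M$ of that proposition, the flatness threshold $1/20$, $\beta=1/(4\ell)$ and $k=k_0/2$. Put $c_0=\tau_0^\ell$. For $p\in\Sigma\cap\overline B_{1/2}$, let $s(p)$ be the largest $r\le1/8$ such that
\[
\sigma_\lambda(B_r(p))\ge c_0\,r^{Q-4+1/4},
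\]
with $s(p)=0$ if there is none. By \eqref{e:count}, $\sigma_\lambda(B_{5/8})\lesssim\sqrt E$. So $s(p)$ is uniformly small, and we may also assume $\lambda\ll c_0$.

If $s(p)<r\le1/8$, then after rescaling $B_r(p)$ both the level and its flux are at most $c_0r^{1/4}$. By Proposition~\ref{p:flux}, $\mathrm H(r,\tau_0r^\beta)$ holds at $p$. By Lemma~\ref{l:center}, Lemma~\ref{l:iter} applies in $B_{1/8}(p)$. Consequently, at each point $p$ of the compact set
\[
\mathcal K=\overline B_{1/2}\cap\big(\Sigma_0\cup\{g\ge k_0\}\big)
\]
we have $s(p)>0$, and $\mu(B_r(p))\lesssim r^{Q-1}$ for $s(p)\le r\le1/8$.

Choose finitely many $p_i\in\mathcal K$, with $s_i=s(p_i)$, such that the balls $B_{2s_i}(p_i)$ are disjoint and the balls $B_{6s_i}(p_i)$ cover $\mathcal K$. Let $\zeta_i$ be a cut-off between $B_{s_i}(p_i)$ and $B_{2s_i}(p_i)$. By \eqref{e:crude}, rescaled, $\int|\nabla\zeta_i|^2+|V|\zeta_i\lesssim s_i^{Q-3}$. So \eqref{e:count} gives
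\begin{equation}\label{e:sum}
\sum_is_i^{Q-9/2}\le CE .
\end{equation}
Here and below $C$ may depend on $c_0$.

\step{Step 2: outside the balls}
Let $\chi$ be a Lipschitz cut-off supported in $B_{1/2}$. We take it to vanish on each $B_{6s_i}(p_i)$ and to equal $1$ on $B_{1/4}\setminus\bigcup_iB_{12s_i}(p_i)$, with $|\nabla\chi|^2\lesssim1+\sum_is_i^{-2}\mathbf 1_{B_{12s_i}(p_i)}$. On its support $g\le k_0$. With $w=w_1$, set
\[
I_1=\int\frac{\chi^2|\nabla\alpha|^2}{\sqrt w},\qquad I_2=\int\frac{\chi^2|\alpha|^2|A|^2}{\sqrt w},\qquad I_3=\int\frac{|\alpha|^2|\nabla\chi|^2}{\sqrt w}.
\]
We test $\Delta\alpha=-V\alpha$ with $\chi^2w^{-1/2}\alpha$. Since $|V|\lesssim|A|^2+|\nabla\alpha|$ and $|\alpha|\lesssim|A|$, we get $I_1\lesssim I_2+I_3$. Next we test \eqref{e:id3} with $\chi^2w^{-1/2}|\alpha|^2\nu'$. Since $|\nabla\nu'|^2\ge|A|^2/2$ on $\spt\chi$, we get $I_2\lesssim k_0(I_1+I_2+I_3)$.

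The constants in these two inequalities depend only on $\G$. For small $k_0$ it follows that $I_1\lesssim I_3$. By H\"older's inequality, Lemma~\ref{l:area} and \eqref{e:sum},
\[
\sigma_1(\chi^2)\le I_1\lesssim E+\sum_is_i^{-2}\int_{B_{12s_i}(p_i)}|\alpha|^{3/2}\lesssim E+\sum_is_i^{Q-9/2}\le CE .
\]

\step{Step 3: inside the balls}
By \eqref{e:crude}, rescaled, $\sigma_{1/s_i}(B_{24s_i}(p_i))\lesssim s_i^{Q-4}$. By \eqref{e:lev}, $\sigma_1(B_{12s_i}(p_i))\lesssim s_i^{Q-4}$. We sum over $i$ using \eqref{e:sum}. Together with Step~2, this gives $\sigma_1(B_{1/4})\le CE$.
\end{proof}

\begin{proposition}[Small tilt]\label{p:Sq}
The statement $(\mathrm S_q)$ holds for every $q\ge1$.
\end{proposition}

\begin{proof}
We argue by induction. Proposition~\ref{p:X} shows that $\mathrm H(r,0)$ holds at every scale, with its constants $M$ and $\delta_1$. By Lemma~\ref{l:center}, Lemma~\ref{l:iter} applies in $B_{1/8}$ with $s=0$.
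\end{proof}

\subsection{Estimates of all orders}

\begin{lemma}[One sheet]\label{l:smooth}
There is $k_1>0$ with the following property. If the intrinsic graph of $\varphi\in C^\infty(D_{2/3})$ is stable, $|\varphi|\le1/20$ and $g\le k_1$, then $\|\varphi\|_{C^J(D_{1/2})}\le C_J\sup|\varphi|$ for every $J$.
\end{lemma}

\begin{proof}
Let $Y_i=X_i^\W+\varphi\,[e_1,e_i]\cdot\partial_t$ for $i\ge2$. These are the projections of the tangent fields $X_i+\xi_iX_1$, where now $\xi_i=Y_i\varphi$ are the components of the slope. We have
\begin{equation}\label{e:mse}
\sum_iY_i\big(b_i(\xi)\big)=0,\quad b(\xi)=\frac{\xi}{\sqrt{1+|\xi|^2}},\qquad [Y_i,Y_l]=[e_i+\xi_ie_1,\,e_l+\xi_le_1]\cdot\partial_t .
\end{equation}
Since $\G$ is plentiful, each $\partial_{t_k}$ is a combination of these commutators, with coefficients smooth in $\xi$.

For $p\in\Sigma$, let $\varphi_p$ be the graph function of $p^{-1}\star\Sigma$. It is obtained from $\varphi-x_1(p)$ by an affine change of variables. For $J\ge2$ put
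\[
\kappa_J(p)=\max\big\{|\partial^\beta\varphi_p(0)|^{1/(\deg\beta-1)}:\ |\beta|\le J,\ \deg\beta\ge2\big\},
\]
where $\deg\beta$ counts the $t$-derivatives twice. This quantity scales like an inverse length. We claim that $\kappa_J$ times the distance from the complement of $\pi^{-1}(D_{2/3})$ is bounded.

Suppose not. When $J=2$ we also let $k_1\to0$ along the sequence of counterexamples. By point-picking and rescaling, we get solutions $\varphi^j$ that are bounded in $C^J$ on a fixed disk, with $\varphi^j(0)=0$ and $\kappa_J(0)=1$. They converge in $C^{J-1}$ to a linear function $\varphi^\infty$ of $x$. For $J=2$ this follows from $\xi\to0$ and the commutator formula; for $J\ge3$ it follows from the case $J=2$. So it suffices to show that $u(0)\to0$ for each derivative $u$ of $\varphi^j$ of order $J$.

Differentiate \eqref{e:mse} $J$ times. The commutator of $Y_i$ with a derivative is a multiple of $\partial_t$. So, apart from the principal part, the only terms of order $J+1$ are $Y$-derivatives of quantities of order at most $J$, with coefficients depending on $\varphi$ and its first derivatives. Hence
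\[
\sum_{i,l}Y_i\big(\partial_lb_i(\xi)\,Y_lu\big)=\sum_iY_iF_i+F_0
\]
with uniformly bounded $F_i$. The Caccioppoli inequality bounds $Yu$ in $L^2_{\rm loc}$. De Giorgi's local boundedness estimate, which needs only \eqref{e:sob} and $\mu(B_r)\lesssim r^{Q-1}$, gives
\[
|u(0)|\le C\,\Big(r^{1-Q}\int_{B_r}u^2\Big)^{1/2}+Cr\qquad\text{for small }r .
\]
It remains to see that $u\to0$ in $L^2_{\rm loc}$. Let $z$ be a derivative of $\varphi^j-\varphi^\infty$ of order $J-1$, so that $z\to0$ uniformly. One integration by parts gives $Yz\to0$ in $L^2_{\rm loc}$. The commutator formula then gives $\int\phi^2|\partial_tz|^2\lesssim\int_{\spt\phi}|Yz|(1+|Y\partial_tz|)\to0$. So all first derivatives of $z$ tend to $0$ in $L^2_{\rm loc}$, and the claim is proved.

Thus \eqref{e:mse} is a linear equation $\sum\partial_lb_i(\xi)\,Y_iY_l\varphi=0$ on $D_{3/5}$. Its coefficients are bounded in every $C^J$, and it satisfies H\"ormander's condition uniformly. The subelliptic estimates \cite{H,K} bound $\|\varphi\|_{C^J(D_{1/2})}$ by $C_J\|\varphi\|_{L^2(D_{3/5})}$.
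\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Choose $q\ge4^{Q-1}\Lambda/\omega$. For each $p\in\Sigma\cap B_{3/4}$, $\Sigma$ is $(q,8\delta)$-flat in $B_{1/4}(p)$. By Proposition~\ref{p:Sq}, if $\delta_0$ is small, then $\Sigma\cap B_{3/4}$ has no characteristic points and $g\le k_1$ there.

So $\pi$ is a proper local diffeomorphism from $\Sigma\cap\pi^{-1}(D_{2/3})$ to $D_{2/3}$, hence a trivial covering. Its sheets are ordered because $\Sigma$ is embedded, and their number is bounded by the area. Lemma~\ref{l:smooth} applies to each of them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:bern}]
We may assume that $v_j\to v$. Theorem~\ref{t:main}, rescaled, shows that $\Sigma_0=\emptyset$ and $\nu=\pm v$ everywhere. Then $A=0$, hence $\alpha=0$, and $\sca{x,v}$ is locally constant on $\Sigma$.
\end{proof}

\begin{remark}[Necessity of plentifulness]\label{r:sharp}
Suppose that a unit vector $\alpha_0$ is orthogonal to $[e_1^\perp,e_1^\perp]$. Put $l(x)=\sca{\alpha_0,[e_1,x]}$ and $\zeta=\sca{\alpha_0,t}-\frac12x_1l(x)$. Then $X_1\zeta=-l(x)$ and $X_i\zeta=0$ for $i\ge2$. So the hypersurface $\{x_1=\delta\sin(\zeta/2\delta)\}$ has $\nu=e_1$ in $B_1$. It is calibrated by $X_1$, hence stable, and its area is bounded. Yet $|\partial_t\varphi(0)|=1/2$ for every $\delta$, so Theorem~\ref{t:main} fails.
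\end{remark}

\section{Compactness}\label{s:comp}

\begin{lemma}[Limits with no curvature]\label{l:planes}
Let $\Sigma_j$ be stable in $B_{R_j}$, $R_j\to\infty$, with locally uniformly bounded areas. Suppose that $\int|A|^2\to0$ on bounded sets. Then every local Hausdorff limit $S$ of $\Sigma_j$ is a locally finite union of parallel vertical hyperplanes.
\end{lemma}

\begin{proof}
The proof has two steps.

\step{Step 1: $S$ is a union of hyperplanes}
Along a subsequence, the images of $\mu_j$ under $p\mapsto(p,\nu(p))$ converge to a measure on $\G\times\mathbb S^{m_1-1}$. We disintegrate it into measures $\mu^v$ on $\G$, indexed by $v\in\mathbb S^{m_1-1}$. For smooth $b$ and test functions $\psi$, \eqref{e:id1} gives $\int b(\nu)E_i\psi\,d\mu_j\to0$. So, for almost every $v$, $\mu^v$ is annihilated by the horizontal fields orthogonal to $v$. As $\G$ is plentiful, its support is a union of hyperplanes $\{\sca{x,v}=h\}$.

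By the density bound, $S$ is the support of $\lim\mu_j$ and has locally finite $(Q-1)$-dimensional Hausdorff measure. So $S$ is a locally finite union of vertical hyperplanes.

\step{Step 2: the hyperplanes do not cross}
Suppose that two of them meet. Move a generic point of their intersection to the origin. We may then assume that, near $0$, $S$ consists of at least two hyperplanes, all containing $\{x_1=x_2=0\}$.

Consider the small disks $\{x_1^2+x_2^2\le\rho^2\}$ obtained by fixing the other coordinates near $0$. Near their boundaries, $\Sigma_j$ converges smoothly to $S$ by Theorem~\ref{t:main}. By Sard's theorem, almost every disk avoids the characteristic set and meets $\Sigma_j$ transversally, in disjoint curves. The arcs among them end near the rays of $S$, and each ray receives at least one end.

Being disjoint, these arcs cannot all join opposite rays. On an arc that does not, the values of $\nu$ at the two ends differ by a fixed amount. By the coarea formula, $\int|d\nu|\,d\mathcal A\ge c>0$ on a fixed ball, for all large $j$.

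On the other hand, take $\lambda=1$, so that $\mathcal A=w\mu$. The field $\sum_kc_kS_k$ has length $(|c|^2+\sca{c,\alpha}^2)^{1/2}$. So \eqref{e:id1} and $\nabla\alpha_k=\alpha_kW+U_k$ give $|d\nu|\lesssim|A|+|W|+w\sqrt\D$. By Lemma~\ref{l:small} and \eqref{e:high}, $\int w(|A|+|W|)\to0$. Moreover,
\[
\int w^2\sqrt\D\lesssim\Big(\int w\D\Big)^{1/2}+\Big(\int w^2\D\Big)^{1/2}\Big(\int|\alpha|^2\Big)^{1/2}\to0
\]
by Lemmas~\ref{l:area} and~\ref{l:small}; here we split the integral according to whether $|\alpha|\le1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:comp}]
By Lemma~\ref{l:area} we may assume that $\mu_j\rightharpoonup\mu_\infty$, that $|A|^2\mu_j\rightharpoonup\mathfrak m$, and that $\Sigma_j\to S$. Call $p\in S$ \emph{regular} if, near $p$ and for all large $j$, $\Sigma_j$ consists of boundedly many intrinsic graphs over a fixed vertical hyperplane, with uniform bounds in every $C^J$. Let $Z$ be the set of the other points of $S$; it is closed.

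Along a further subsequence, these graphs converge smoothly to ordered solutions of \eqref{e:mse}. The difference of two such solutions satisfies a linear equation whose principal part is built from H\"ormander vector fields. By Bony's maximum principle \cite{Bo}, two limit graphs either coincide or are disjoint. This proves (1) and (2).

Fix $\beta>0$, and let $p\in S$ satisfy $\mathfrak m(B_r(p))=O(r^{Q-3+\beta})$ as $r\to0$. By Vitali's lemma, the points where this fails form a set of zero $(Q-3+\beta)$-dimensional Hausdorff measure. So (3) follows once we show that $p$ is regular.

We apply Lemma~\ref{l:mono} to $\Sigma_j$ with $f=1$ and let $j\to\infty$. This gives $\mu_\infty(B_r(p))\le\Lambda r^{Q-1}$ for some $\Lambda$ and all small $r$. Choose $r_i\to0$ such that the rescalings of $S$ at $p$ by $r_i$ converge to a set $S'$. If $j_i\to\infty$ fast enough, the corresponding rescalings of $\Sigma_{j_i}$ converge to $S'$ and satisfy the hypotheses of Lemma~\ref{l:planes}. So $S'$ is a single vertical hyperplane near the origin.

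Hence, at some small scale around $p$, all $\Sigma_j$ with $j$ large satisfy the hypotheses of Theorem~\ref{t:main}, with $2^Q\Lambda$ in place of $\Lambda$. Thus $p$ is regular.
\end{proof}

\end{document}
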